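\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\T}{{\mathbb T}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{notation}{Notation}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\title{Extremal conformal dendrites}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The universal integral means spectrum $B(t)$ describes the most singular
behaviour of harmonic measure in simply connected planar domains. For
$0<|t|<2$ its extremals are expected to be fractal, but they have been
studied only through approximations.

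We construct extremal fractals for all these $t$ and describe them. They
are dendrites whose complements are John domains, they satisfy an
Euler--Lagrange equation of Schiffer type, and at every scale their
integral means are within a constant factor of the largest possible. As
applications we prove that $B$ is strictly convex on $[-2,2]$, and that the
maximal $n$-th coefficient, both in the class $\Sigma$ and among bounded
univalent functions, is comparable to $n^{B(1)-1}$.
\end{abstract}

\section{Introduction}

A classical extremal problem for univalent functions is treated in three
steps. One shows that an extremal exists, finds an equation for it by a
variation, and reads its shape off the equation. This works well when the
answer is a system of analytic slits. For a large group of problems the
answer is believed to be a fractal, and there the method has not been
available.

A typical case is the coefficient problem for the class $\Sigma$ of univalent
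functions $f(z)=z+b_1z^{-1}+\dots$ in $\D_-=\{|z|>1\}$. Carleson and Jones
\cite{CJ} proved that $\max|b_n|=n^{\gamma-1+o(1)}$, where $\gamma$ is the
growth exponent of the longest Green's lines, and that the same exponent
governs bounded univalent functions. The search for an extremal domain went
through Julia sets, snowflakes, and the random conformal snowflakes of
Beliaev and Smirnov \cite{BS,BSecm}. Snowflakes come arbitrarily close to
the extremal exponent. They do not tell us whether there is a best fractal,
or what it looks like.

In this paper we carry out the three classical steps for the whole
nontrivial range of the real universal spectrum, which includes the
exponent $\gamma$.

\subsection{Universal spectrum}

The {\em integral means spectrum} of $f\in\Sigma$ and the {\em universal
spectrum} are
$$
\beta_f(t)=\limsup_{\delta\to0+}
\frac{\log\int_0^{2\pi}|f'((1+\delta)e^{i\theta})|^t\,d\theta}{\log(1/\delta)},
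\qquad B(t)=\sup_{f\in\Sigma}\beta_f(t),\qquad t\in\R .
$$
The function $B$ is convex, it is also the universal spectrum of bounded
univalent functions, and $\gamma=B(1)$. Its Legendre-type transform
\begin{equation}\label{legendre}
F(\alpha)=\inf_{t\in\R}\big(\alpha(B(t)-t+1)+t\big),\qquad\alpha>1/2,
\end{equation}
is the universal dimension spectrum of harmonic measure in simply connected
domains. See Makarov's survey \cite{Ma} for these facts.

We need two results on the size of $B$. The first, from \cite{CM,JM,Ma}, is
\begin{equation}\label{lower}
B(t)>\max(0,|t|-1),\qquad 0<|t|<2 .
\end{equation}
The second is that $B(t)=|t|-1$ for $|t|\ge2$. For $t\ge 2$ this is classical.
For $t\le-2$ it is Brennan's conjecture, proved in 2026 by OpenAI
\cite{O1}. By convexity,
\begin{equation}\label{upper}
B(t)\le |t|/2<1,\qquad |t|<2 .
\end{equation}
Our construction of the extremals and the proof of the John property use
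only (\ref{lower}).

Kraetzer \cite{Kr} conjectured that $B(t)=t^2/4$ on $[-2,2]$. This was
disproved at $t=-1$ in \cite{O2}. Binder, Ivrii, Prause and Smirnov
\cite{BIPS} then proved that $B(t)\le t^2/4$ and announced strict inequality
for $0<|t|<2$. So the conjectured formula is gone, and it is pointed out in
\cite{BIPS} that it is unclear whether the new method can describe the
extremal map.

Little was known about such a map. One can glue a sequence of better and
better approximants into one domain, but this gives no control of the
geometry and no bound at every scale. Jin \cite{Jin} showed that a quasidisc
is never extremal. The closest thing to an extremal object is the
affine-covariant probability law on univalent maps which is used in
\cite{O2} to average an inequality.

\subsection{Extremal fractals}

Fix $t$ with $0<|t|<2$. For $\beta>B(t)$ the functional
$$
\int_{1<|z|<2}|f'(z)|^t(|z|-1)^{\beta-1}\,dA(z)
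$$
attains its maximum on $\Sigma$. Take a maximizer, normalise the integrand
to a probability measure, and let $\beta$ decrease to $B(t)$. Along a
subsequence we get a function $f\in\Sigma$ and a probability measure $\mu$ on
the unit circle $\T$. We show that {\em every} such limit has the following
properties, with constants that depend only on $t$.

The complement of $f(\D_-)$ is a dendrite, that is, a locally connected
continuum without simple closed curves, and $f(\D_-)$ is a John domain
(Theorem \ref{thm:john}). The function $f$ is extremal at all scales at once
(Theorem \ref{thm:power}): for $0<\delta\le1$,
$$
\int_{|z|=1+\delta}|f'|^t\,|dz|\ \asymp\
\max_{g\in\Sigma}\int_{|z|=1+\delta}|g'|^t\,|dz|\ \asymp\ \delta^{-B(t)} .
$$
With $q=1+B(t)-t$, the pair $(f,\mu)$ solves the equation
(Theorem \ref{thm:EL})
$$
t\,z^2f'(z)^2\int_\T\frac{d\mu(x)}{(f(z)-f(x))^2}
=t-2q\int_\T\frac{xz}{(z-x)^2}\,d\mu(x).
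$$
For $t>0$ every piece of the dendrite is as extremal as the whole, and the
harmonic measures on the different sides of a branch are comparable
(Theorem \ref{thm:gibbs}).

Two consequences do not mention the extremals. The spectrum $B$ is strictly
convex on $[-2,2]$, so $F$ is continuously differentiable
(Theorem \ref{thm:convex}). The maximal coefficients in $\Sigma$ and among
bounded univalent functions are both comparable to $n^{\gamma-1}$
(Theorem \ref{thm:coef}). We do not find the value of $B(t)$, and we do not
know whether the extremal is unique or whether $B$ is differentiable.

The main idea is to measure the amount of $\mu$ near a point $z$ in two
ways, once in $\D_-$ and once in the image. Variations show that the two
quantities are comparable. The first decays exponentially as $z$ moves along
a hyperbolic geodesic. The second changes only polynomially with the
Euclidean position of $f(z)$ and its distance to the boundary. This leaves no
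room for long corridors or narrow entrances.

Several tools are borrowed. Attaching small copies of one domain to another
is the basic step of the snowflake constructions in \cite{CJ,Ma,BS}. The
variation is Schiffer's (see \cite{Du}), and we use subharmonicity in its
parameter as in the theory of holomorphic motions \cite{AIM}. The measure
$\mu$ is obtained as in Patterson's construction \cite{Pa}, and
Theorem \ref{thm:gibbs} is an analogue of Sullivan's shadow lemma \cite{Su}.
The differential inequality in Lemma \ref{l:diverge} is modelled on the
one for the susceptibility in percolation \cite{AN}.

In Section \ref{sec:problem} we set up the extremal problem. In
Section \ref{sec:variations} we construct the extremals and derive the
equation. Their geometry is studied in Section \ref{sec:geometry}, and strict
convexity is proved in Section \ref{sec:convex}. The coefficient problem is
treated in Appendix \ref{sec:coef}.

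\section{Extremal problem}\label{sec:problem}

Throughout the paper $0<|t|<2$. Constants $c,C$ and those implied by
$\lesssim$, $\asymp$, $O(\cdot)$ depend only on $t$, unless we say otherwise.
For $f\in\Sigma$ let $K=K_f$ be the complement of $f(\D_-)$. Recall that
$\Sigma$ is compact, $K\subset\{|w|\le2\}$, and $|f(z)-z|\le3$. We put
$\A=\{1<|z|<2\}$ and
$$
y(z)=|z|-1,\qquad r(z)=y(z)|f'(z)|,\qquad d\nu_f=|f'|^ty^{\beta-1}\,dA,
$$
$$
S(\beta)=\sup_{f\in\Sigma}\nu_f(\A),\qquad
\beta_0=\inf\{\beta:S(\beta)<\infty\}.
$$
By the distortion theorem $B(t)\le\beta_0<\infty$. We will see in
Theorem \ref{thm:power} that $\beta_0=B(t)$. Let
$$
q_\beta=1+\beta-t,\qquad q=q_{\beta_0},\qquad \kappa=\min(1,q,q+2t).
$$
By (\ref{lower}) we have $\kappa>0$.

Unless stated otherwise, $\beta_0<\beta\le\beta_0+1$. For
$\beta_0<\beta'<\beta$ we have
$\nu_f(\{y<\epsilon\})\le\epsilon^{\beta-\beta'}S(\beta')$, so $\nu_f(\A)$ is
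continuous on $\Sigma$. We choose any maximizer $f_\beta$ and denote by
$\mu_\beta$ the probability measure $\nu_{f_\beta}/S(\beta)$ on $\A$.

\subsection{Dyadic arcs}

\begin{notation}
The letters $I,J$ denote dyadic arcs of $\T$, and $|I|=2^{-n}$ for an arc of
generation $n$. An arc $J\subset I$ has {\em depth} $k$ in $I$ if
$|J|=2^{-k}|I|$. If $x_I$ is the midpoint of $I$, we write
$$
z_I=(1+|I|)x_I,\qquad w_I=f(z_I),\qquad
\widehat I=\{\rho x:\ x\in I,\ 1<\rho\le1+|I|\}.
$$
For any function of $z$, the subscript $I$ means its value at $z_I$. Finally,
$$
m(z)=r(z)^ty(z)^{q_\beta},\qquad
\Delta(z,z')=\frac{(|f(z)-f(z')|+r(z)+r(z'))^2}{r(z)r(z')} .
$$
\end{notation}

By Koebe's theorems \cite{Po}, $\nu_f(\widehat I)\asymp\sum_{J\subset I}m_J$,
and the following hold.
\begin{itemize}
\item[(D1)] $r_I\asymp\dist(w_I,K)\lesssim1$, $r_\T\asymp1$, and the discs
$D(w_I,cr_I)$ are disjoint. If $J$ is a child of $I$, or a neighbour of the
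same generation, then $r_J\asymp r_I$ and $|w_J-w_I|\lesssim r_I$.
\item[(D2)] If $J$ has depth $k$ in $I$, then
$4^{-k}\lesssim r_J/r_I\lesssim4^k$.
\end{itemize}
The boundary averages of $\log|f'|$ over dyadic arcs form a martingale, and
the average over $I$ is $\log|f'(z_I)|+O(1)$, see \cite{Ma89}. The increments
at the two children of an arc are bounded and opposite, so we can always
step back towards the initial value. This gives one more property.
\begin{itemize}
\item[(D3)] Every $I$ contains a chain $I=I_0\supset I_1\supset\dots$, with
$I_k$ of depth $k$, such that $|f'(z_{I_k})|\asymp|f'(z_I)|$.
\end{itemize}

\begin{lemma}\label{l:local}
For every $f\in\Sigma$ and $I$ there is $g\in\Sigma$ such that, for all $k\ge0$,
$$
\sum_{J\text{ of depth }k\text{ in }I}
\Big(1+\frac{|w_J-w_I|}{r_I}\Big)^{-2t}r_J^t\ \lesssim\
r_I^t\sum_{|J|=2^{-k}}r_J(g)^t .
$$
In particular,
\begin{equation}\label{local}
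\sum_{J\subset I}\Big(1+\frac{|w_J-w_I|}{r_I}\Big)^{-2t}m_J\lesssim S(\beta)\,m_I .
\end{equation}
\end{lemma}

\begin{proof}
Let $\tau$ be an automorphism of $\D_-$ with $\tau(\infty)=z^*=(1+2|I|)x_I$.
For suitable constants, $g=c_1/(f\circ\tau-f(z^*))+c_2$ is in $\Sigma$, and
$|c_1|\asymp r_I$. On $\widehat I$ we have $|(\tau^{-1})'|\asymp1/|I|$ and
$|f(z)-f(z^*)|\asymp r_I+|f(z)-w_I|$. So the points $\tau^{-1}(z_J)$ are
hyperbolically separated and lie at distance $\asymp2^{-k}$ from $\T$. At such
a point the function $r$ of $g$ is comparable to
$(r_J/r_I)(1+|w_J-w_I|/r_I)^{-2}$. This proves the first inequality. Multiply
it by $(2^{-k}|I|)^{q_\beta}$ and sum over $k$ to get the second.
\end{proof}

For $t>0$ this lemma says little about the parts of $f(\widehat I)$ that are
far from $w_I$. We reach them through the following arcs.

\begin{definition}
Fix $I$, and for $J$ of depth $k$ in $I$ put $\langle J\rangle=(1+k)^2r_J$. We
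call $J$ a {\em record} of $I$ if $\langle J\rangle\ge\langle J'\rangle$
whenever $J\subset J'\subset I$. For any $J\subset I$ we denote by $J^*$ an arc
between $J$ and $I$ with the largest value of $\langle\cdot\rangle$. It is a record.
\end{definition}

\begin{lemma}\label{l:records}
{\rm(a)} If $J^*$ has depth $k$, then $r_J\le r_{J^*}$,
$|w_J-w_{J^*}|\lesssim(1+k)r_{J^*}$, and $|w_J-w_I|\lesssim\langle J^*\rangle$.

{\rm(b)} There are at most $C(1+k)^5$ records of depth $k$.

{\rm(c)} Let $J$ be a record of depth $k$ and let $s\asymp\max(r_I,r_J)$. Let
$J^+$ be the smallest arc containing $I$ with $r_{J^+}\ge s$, or $\T$ if there
is none, and let $j\ge k$ be the depth of $J$ in $J^+$. Then
$r_J\lesssim r_{J^+}$ and $\Delta(z_J,z_{J^+})\lesssim(1+j)^C$.
\end{lemma}

\begin{proof}
The arc of depth $j$ between $J$ and $I$ has
$r\le\langle J^*\rangle/(1+j)^2$. Summing these bounds and using (D1) we get (a).

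Consider the records of depth $k$ with $r_J\in[s,2s]$. The disjoint discs
$D(w_J,cs)$ lie within distance $C(1+k)^2s$ of $w_I$, so there are at most
$C(1+k)^4$ of them. By (D2) only $C(1+k)$ dyadic values of $s$ occur. This
proves (b).

In (c) we have $r_{J^+}\asymp s\lesssim\langle J\rangle$ by (D1), and every arc
between $J$ and $J^+$ has $r\lesssim\langle J\rangle$. Hence
$|w_J-w_{J^+}|\lesssim(1+j)^3r_J$, and the claim follows.
\end{proof}

\begin{lemma}\label{l:diverge}
We have $\mu_\beta(\widehat I)\lesssim|I|^\kappa$ and
$S(\beta)\gtrsim1/(\beta-\beta_0)$.
\end{lemma}

\begin{proof}
For $t<0$ the first claim follows from (\ref{local}), since
$m_I\lesssim|I|^{q+2t}$ by (D2). For $t>0$ we group the arcs $J\subset I$
according to $J^*$ and apply (\ref{local}) in $J^*$. By Lemma \ref{l:records},
$$
\sum_{J\subset I}m_J\lesssim
S(\beta)\sum_{k\ge0}\ \sum_{\text{records }J\text{ of depth }k}(1+k)^{2t}m_J
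\lesssim S(\beta)|I|^q\sum_{k\ge0}(1+k)^92^{-kq}.
$$

For the second claim we allow $\beta_0-q/2\le\beta\le\beta_0+1$. Let $n(J)$ be
the generation of $J$ and let
$S_N(\beta)=\sup_f\sum_{n(J)\le N}m_J$, so that $1\lesssim S_N<\infty$. We show that
\begin{equation}\label{square}
\sum_{n(J)\le N}n(J)\,m_J\lesssim S_N(\beta)^2 .
\end{equation}
Put $\Pi(J)=\sum_{I\supset J}(1+|w_J-w_I|/r_I)^{-2t}$. Lemma \ref{l:local} gives
$\sum_{n(J)\le N}\Pi(J)m_J\lesssim S_N^2$. If $t<0$, then $\Pi(J)\ge n(J)$ and
we are done.

Let $t>0$. By (D1) at most $C2^{nq/4}$ arcs of generation $n$ have
$r_J>2^{-nq/8}$. Each has $m_J\lesssim2^{-nq/2}$, so together these arcs
contribute $O(1)$ to (\ref{square}). For any other $J$ of generation $n$, let
$r_0,\dots,r_n$ be the values of $r$ along the chain from $\T$ to $J$, and put
$\ell_k=r_k+\dots+r_n$. Since $\ell_k\lesssim\ell_{k+1}$,
$$
cn-C\le\log\frac{\ell_0}{\ell_n}\le\sum_{k<n}\frac{r_k}{\ell_{k+1}}
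\lesssim\sum_{k<n}\frac{r_k}{\ell_k}.
$$
So for large $n$ a fixed proportion of the ratios $r_k/\ell_k\le1$ is bounded
below. The $k$-th term of $\Pi(J)$ is $\gtrsim(r_k/\ell_k)^{2t}$ and the last
term is $1$. Hence $\Pi(J)\gtrsim n$, which proves (\ref{square}).

The function $S_N$ is convex in $\beta$, and (\ref{square}) gives
$|S_N'|\lesssim S_N^2$ almost everywhere. Thus $1/S_N$ is Lipschitz, uniformly
in $N$. As $N\to\infty$ it tends to $0$ for $\beta<\beta_0$, and to a quantity
comparable to $1/S(\beta)$ for $\beta>\beta_0$.
\end{proof}

\subsection{Attaching copies of a maximizer}

\begin{lemma}\label{l:attach}
Let $f\in\Sigma$ and $y\le1/100$. Let $x_j\in\T$ be points at mutual distances
at least $10y$, and put $z_j=(1+y)x_j$. There is a simply connected domain $U$
with $\D_-\setminus\bigcup\overline D(x_j,2y)\subset U\subset\D_-$ such that the
following holds. If $\psi:\D_-\to U$ is the Riemann map fixing $\infty$ and
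$g=f\circ\psi/\psi'(\infty)+\mathrm{const}\in\Sigma$, then
$$
\nu_g\Big(\psi^{-1}\Big(\bigcup D(x_j,2y)\Big)\Big)\gtrsim S(\beta)\sum_jm(z_j).
$$
\end{lemma}

\begin{proof}
Let $\phi$ be a rotation of $f_\beta$ for which $E=\A\cap\{\Re\xi\ge0\}$
carries at least half of $\nu_\phi(\A)$. Put $T_j(w)=x_j(1+y+yw/10)$. Let $H_j$
be the union of $T_j(K_\phi)$ and the curve $s\mapsto T_j(\phi(-s))$, $s>1$,
stopped when it first hits $\T$. Since $|\phi(\xi)-\xi|\le3$, this happens
before $s=15$, and $H_j\subset D(x_j,2y)$. Let $U$ be the component of
$\D_-\setminus\bigcup H_j$ containing $\infty$. Its Green's function
$G=\log|\psi^{-1}|$ satisfies
$\log(|z|/(1+2y))\le G(z)\le\log|z|$, and $\psi'(\infty)$ has modulus $\asymp1$.

The map $T_j\circ\phi$ sends the domain
$$
V=\{1<|\xi|<3,\ |\arg\xi|<3\pi/4\}\cup\{1<|\xi|<40,\ \Re\xi>0\}
$$
into $U$. The function $G\circ T_j\circ\phi$ is positive and harmonic in $V$,
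and it is $\gtrsim y$ at $\xi=30$. By Harnack's inequality and Hopf's lemma it
is $\gtrsim y\cdot y(\xi)$ on $E$.

So $\eta=\psi^{-1}\circ T_j\circ\phi$ maps $E$ into $\A$, and
$y(\eta(\xi))\gtrsim y\cdot y(\xi)$. Both $y(\eta)|\psi'(\eta)|$ and
$y\cdot y(\xi)|\phi'(\xi)|$ are comparable to
$\dist(T_j\phi(\xi),\partial U)$, whence $|\eta'|\asymp y(\eta)/y(\xi)$. Also
$T_j\phi(E)\subset\overline D(z_j,y/2)$, where $|f'|\asymp|f'(z_j)|$.
Therefore the pull-back of $\nu_g$ to $E$ is comparable to
$$
r(z_j)^t\Big(\frac{y(\eta)}{y(\xi)}\Big)^{q_\beta}d\nu_\phi\gtrsim m(z_j)\,d\nu_\phi .
\qedhere
$$
\end{proof}

\begin{corollary}\label{c:upper}
For all $f\in\Sigma$ and $0<\delta\le1$ we have
$\int_{|z|=1+\delta}|f'|^t\,|dz|\lesssim\delta^{-\beta_0}$.
\end{corollary}

\begin{proof}
We may assume that $\delta\le1/100$. Apply the lemma with $y=\delta$ and
$\asymp1/\delta$ equally spaced points. Since $\nu_g(\A)\le S(\beta)$, we get
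$\delta^\beta\int|f'|^t\asymp\sum m(z_j)\lesssim1$. The constant does not
depend on $\beta$, so we can let $\beta\to\beta_0$.
\end{proof}

\section{Variations of an extremal}\label{sec:variations}

All our competitors have the form
\begin{equation}\label{competitor}
\tilde f=\chi'(\infty)\,h\circ f\circ\chi^{-1}+\mathrm{const},
\end{equation}
where $\chi$ fixes $0$ and $\infty$ and commutes with the reflection in $\T$.
Where $\chi$ and $h\circ f$ are conformal, the pull-back of $\nu_{\tilde f}$ by
$\chi$ is $|h'\circ f|^t\,\Theta\,d\nu_f$, with
$$
\Theta(z)=|\chi'(\infty)|^t|\chi'(z)|^{2-t}
\Big(\frac{y(\chi(z))}{y(z)}\Big)^{\beta-1}.
$$
On $\T$ this becomes $\Theta=|\chi'(\infty)|^t|\chi'|^{q_\beta}$.

\begin{lemma}\label{l:cost}
Let $x_0\in\T$ and $y\le1/100$. There is a function $\theta:\A\to[0,1]$,
vanishing on $D(x_0,12y)$, such that
$$
\int(1-\theta)\,d\mu_\beta\lesssim
\int\min\Big(1,\frac{y^2}{|z-x_0|^2}\Big)d\mu_\beta\lesssim y^\kappa ,
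$$
and such that for every $\chi$ as above which is univalent outside
$\overline D(x_0,3y)$ we have $\Theta\ge\theta$ and $\chi(z)\in\A$ wherever $\theta>0$.
\end{lemma}

\begin{proof}
By the area theorem, for $u,v$ outside $D(x_0,6y)$,
\begin{equation}\label{area}
\log\frac{\chi(u)-\chi(v)}{\chi'(\infty)(u-v)}=O\Big(\frac{y^2}{|u-x_0||v-x_0|}\Big).
\end{equation}
The pair $(u,v)=(-x_0,0)$ gives $|\chi'(\infty)|=1+O(y^2)$. Let $z\in\A$ and
$|z-x_0|\ge12y$. Use the pairs $(z,z)$, $(z,0)$ and $(z,1/\bar z)$, noting
that $|\chi(z)-\chi(1/\bar z)|=|\chi(z)|-1/|\chi(z)|$. We get
$\Theta(z)=1+O(y^2/|z-x_0|^2)$ and $|\chi(z)|=|z|+O(y^2/|z-x_0|)$. So, with $C$
large, we can take $\theta=\max(0,1-Cy^2/|z-x_0|^2)$ for $|z|<2-Cy^2$ and
$\theta=0$ elsewhere. The outer ring has mass $O(y^2)$, and the last
inequality follows from Lemma \ref{l:diverge}.
\end{proof}

Next we describe the {\em Schiffer variation} at a point $z_0=(1+y)x_0$, where
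$0<y\le1$. Let $w_0=f(z_0)$ and $s=c\,r(z_0)$, with $c$ so small that
$D(w_0,2s)\subset f(D(z_0,y/2))$. For $|\lambda|\le1/2$ put
$$
h_\lambda(w)=\begin{cases}w+\lambda s^2/(w-w_0),&|w-w_0|\ge s,\\
w+\lambda(\bar w-\bar w_0),&|w-w_0|\le s.\end{cases}
$$
Let $\chi_\lambda$ be the quasiconformal map of the sphere which fixes
$0,1,\infty$, commutes with the reflection, and has in $\D_-$ the same Beltrami
coefficient as $h_\lambda\circ f$. It is conformal near $\T$ and outside
$\overline D(x_0,3y)$, and (\ref{competitor}) defines a function in $\Sigma$.
Parseval's identity for $(1-\lambda u)^{t/2}$ shows that
\begin{equation}\label{gain}
\text{the mean of }|h_\lambda'(w)|^t\text{ over }|\lambda|=\tfrac12
\text{ is at least }1+\frac{t^2s^4}{16|w-w_0|^4},\qquad|w-w_0|>s.
\end{equation}

\begin{lemma}\label{l:holder}
The maximizers $f_\beta$ satisfy $r(z)\lesssim y(z)^{\kappa/4}$ in $\A$, and the
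sets $K_{f_\beta}$ have no interior points.
\end{lemma}

\begin{proof}
Let $y=y(z_0)\le1/100$. Maximality of $f_\beta$ gives
$\int|h_\lambda'\circ f_\beta|^t\,\theta\,d\mu_\beta\le1$. Averaging over
$\lambda$ and using Lemma \ref{l:cost} we get
$(1+c\,r(z_0)^4)(1-Cy^\kappa)\le1$. This proves the first claim. If
$K_{f_\beta}$ contained a disc $\overline D(w_0,s)$, then all the functions
$h_\lambda\circ f_\beta$ would be in $\Sigma$, and by (\ref{gain}) one of them
would be better than $f_\beta$.
\end{proof}

So the maximizers are uniformly H\"older continuous on $\overline\A$, and the
following objects exist by compactness.

\begin{definition}
An {\em extremal pair} is a pair $(f,\mu)$ such that, for some
$\beta_n\downarrow\beta_0$, the maximizers $f_{\beta_n}$ converge to $f$
uniformly on $\{|z|\ge1\}$ and $\mu_{\beta_n}\to\mu$ weakly on $\overline\A$.
\end{definition}

From now on $(f,\mu)$ is an extremal pair and $m=r^ty^q$. By
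Lemma \ref{l:diverge}, $\mu$ is a probability measure on $\T$ without atoms.
Passing to the limit in (\ref{local}) we get
\begin{equation}\label{shadow}
\int_I\Big(1+\frac{|f(x)-w_I|}{r_I}\Big)^{-2t}d\mu(x)\lesssim m_I .
\end{equation}

\begin{lemma}\label{l:dendrite}
The set $K=K_f$ equals $f(\T)$ and is a dendrite.
\end{lemma}

\begin{proof}
An interior point of $K$ is at positive distance from $f(\{|z|\ge1\})$. By
uniform convergence it would be an interior point of $K_{f_{\beta_n}}$ for
large $n$, which is impossible. So $K=f(\T)$, a locally connected continuum.
It has connected complement and empty interior, so it contains no simple
closed curve.
\end{proof}

\subsection{Euler--Lagrange equation}

We put
$$
Q(w)=\int\frac{d\mu(x)}{(w-f(x))^2},\qquad
W(z)=t-2q\int\frac{xz}{(z-x)^2}\,d\mu(x),
$$
$$
P(z)=\int\frac{y(z)^2}{|z-x|^2}\,d\mu(x),\qquad
E(z)=\int\frac{r(z)^4}{|f(z)-f(x)|^4}\,d\mu(x).
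$$

\begin{theorem}\label{thm:EL}
Every extremal pair satisfies
\begin{equation}\label{EL}
t\,z^2f'(z)^2\,Q(f(z))=W(z),\qquad z\in\D_- .
\end{equation}
Moreover, for $1<|z|\le2$,
\begin{equation}\label{stable}
E(z)\lesssim P(z)\qquad\text{and}\qquad m(z)\lesssim P(z).
\end{equation}
\end{theorem}

\begin{proof}
Fix $z_0=(1+y)x_0$ with $0<y\le1$, and define $w_0,s,h_\lambda,\chi_\lambda$
for $f$. Apply the same $h_\lambda$ to $f_{\beta_n}$. The corresponding
quasiconformal maps converge to $\chi_\lambda$ and are conformal in a fixed
neighbourhood of $\T\cup\{\infty\}$. So maximality gives in the limit
\begin{equation}\label{max}
\int|h_\lambda'(f(x))|^t\,|\chi_\lambda'(\infty)|^t\,|\chi_\lambda'(x)|^q\,d\mu(x)\le1,
\end{equation}
with equality at $\lambda=0$.

The Beltrami coefficient of $\chi_\lambda$ is $\lambda\omega+\bar\lambda\omega^*$.
Here $\omega=\overline{f'}/f'$ on $f^{-1}(D(w_0,s))$ and $\omega=0$ elsewhere,
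and $\omega^*(u)=\overline{\omega(1/\bar u)}\,u^2/\bar u^2$. Let
$G_{\lambda,\lambda'}(z)=z+O(1/z)$ be the principal solution with coefficient
$\lambda\omega+\lambda'\omega^*$. It is holomorphic in $(\lambda,\lambda')$, see
\cite[Chapter 5]{AIM}. Put $G_\lambda=G_{\lambda,\bar\lambda}$. Then
$\chi_\lambda=\chi_\lambda'(\infty)(G_\lambda-G_\lambda(0))$, and by symmetry
$|\chi_\lambda'(0)\chi_\lambda'(\infty)|=1$. Hence
$|\chi_\lambda'(\infty)|=|G_\lambda'(0)|^{-1/2}$, and the integrand in
(\ref{max}) is $e^{L}$ with
$$
L=t\log|h_\lambda'(f(x))|+q\log|G_\lambda'(x)|-\tfrac{t+q}2\log|G_\lambda'(0)| .
$$

{\em First variation.} At a point $u$ off the support of the coefficient,
the first order term of $\log G_\lambda'(u)$ is
$-\frac1\pi\int(\lambda\omega+\bar\lambda\omega^*)(z)(z-u)^{-2}dA(z)$. Change
the variable to $w=f(z)$ and use the mean value property in $D(w_0,s)$. With
$\sigma=s^2/f'(z_0)^2$ we get
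$$
\log G_\lambda'(u)=-\frac{\lambda\sigma}{(z_0-u)^2}
-\frac{\bar\lambda\bar\sigma}{\bar z_0^2(1-u\bar z_0)^2}+O(|\lambda|^2).
$$
Therefore
$$
L=-\Re\Big[\frac{\lambda\sigma}{z_0^2}\Big(
\frac{t\,z_0^2f'(z_0)^2}{(w_0-f(x))^2}+q\,\frac{z_0^2+x^2}{(z_0-x)^2}-t-q\Big)\Big]
+O(|\lambda|^2).
$$
By (\ref{max}) the integral of the linear term vanishes for all $\lambda$. This
is (\ref{EL}) at $z_0$, and analytic continuation gives it in all of $\D_-$.

{\em Second variation.} For $|\lambda|,|\lambda'|\le1/2$ and
$u\in\T\cup\{0\}$ we have
$$
\big|\log|G_{\lambda,\lambda'}'(u)|\big|\lesssim y^2/|u-z_0|^2 .
$$
For $|u-x_0|\ge6y$ this follows from the area theorem. For other $u$ it
follows, after rescaling by $y$, from the compactness of normalised
$3$-quasiconformal maps, since $G_{\lambda,\lambda'}$ is conformal in $D(u,cy)$.
The function $\log|G'_{\lambda,\lambda'}(u)|$ is pluriharmonic in
$(\lambda,\lambda')$, so its first and second derivatives at the origin obey
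the same bound. The function $\log|h_\lambda'|$ is harmonic in $\lambda$. Thus
at $\lambda=0$
$$
\partial_\lambda L=-\frac{t\,s^2}{2(f(x)-w_0)^2}+O\Big(\frac{y^2}{|x-z_0|^2}\Big),
\qquad
\partial_\lambda\partial_{\bar\lambda}L=O\Big(\frac{y^2}{|x-z_0|^2}\Big).
$$
The Laplacian of the left side of (\ref{max}) is not positive at $\lambda=0$,
that is,
$\int(|\partial_\lambda L|^2+\partial_\lambda\partial_{\bar\lambda}L)\,d\mu\le0$.
Since $y\le|x-z_0|$, this gives $E(z_0)\lesssim P(z_0)$.

{\em Attaching a copy.} For $y>1/100$ we have $m(z_0)\asymp1\asymp P(z_0)$.
Otherwise apply Lemma \ref{l:attach} to $f_{\beta_n}$ and the single point
$x_0$. The map $\chi=\psi^{-1}$ extends by reflection to a univalent function
outside $\overline D(x_0,3y)$, and $g$ has the form (\ref{competitor}) with
$h=\mathrm{id}$. Adding the new mass to what remains of the old one we get
$$
c\,\big(y|f_{\beta_n}'(z_0)|\big)^ty^{q_{\beta_n}}+\int\theta\,d\mu_{\beta_n}\le1 .
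$$
By Lemma \ref{l:cost}, in the limit this gives $m(z_0)\lesssim P(z_0)$.
\end{proof}

\begin{rem}
For $t\le-2$ we have $q=-2t$, and (\ref{EL}) is solved by the slit map
$f(z)=z+1/z$ and a unit mass at $x=1$, as one would expect.
\end{rem}

\section{Geometry of an extremal}\label{sec:geometry}

In this section $1<|z|\le2$ and $w=f(z)$. The main result is the following.

\begin{theorem}\label{thm:john}
For every extremal pair, $K$ is a dendrite and
\begin{equation}\label{john}
r_J\lesssim2^{-ck}r_I\qquad\text{whenever $J$ has depth $k$ in $I$.}
\end{equation}
Hence $f(\D_-)$ is a John domain: the length of $f([z/|z|,z])$ is at most
$C\dist(f(z),K)$.
\end{theorem}

The quantity $P(z)$ measures the mass of $\mu$ near $z$. For a chain
$I_0\supset\dots\supset I_k$ of successive generations, the definition of $P$ gives
\begin{equation}\label{chain}
4^{-k}P_{I_0}\lesssim P_{I_k}\lesssim P_{I_0},\qquad
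P_{I_k}\lesssim4^{-k}P_{I_0}+\sum_{j=1}^k4^{j-k}\mu(3I_j),
\end{equation}
where $3I$ is the union of $I$ and its two neighbours. The counterpart of $P$
in the image plane is
$$
a(z)=r(z)^2|Q(w)|+r(z)^3|Q'(w)|+E(z).
$$
It is positive, and clearly
\begin{equation}\label{ball}
\mu\{x:|f(x)-w|\le Lr(z)\}\le L^4a(z).
\end{equation}

\begin{lemma}\label{l:a}
We have

{\rm(a)} $a(z)\lesssim P(z)$;

{\rm(b)} $a(z')\lesssim\Delta(z,z')^Ca(z)$;

{\rm(c)} $P(z)\lesssim r(z)^2|Q(w)|+\mu\big(D(z/|z|,Cy(z))\big)$.
\end{lemma}

\begin{proof}
By (\ref{EL}), $r^2|Q(w)|\asymp y^2|W(z)|\lesssim P(z)$. This holds for
$|z|\le3$, so Cauchy's estimate in $D(w,cr)$ bounds the term with $Q'$. Together
with (\ref{stable}) this proves (a).

For (b) put $\Delta=\Delta(z,z')$, $r=r(z)$, $w'=f(z')$, $u=w-f(x)$ and
$u'=w'-f(x)$. We have $|u|\gtrsim r$ and $|u'|\gtrsim r(z')$. So the ratios
$|u|/|u'|$, $r/r(z')$, their inverses, and $|u'-u|/r$ are all $\lesssim\Delta$.
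This gives $E(z')\lesssim\Delta^CE(z)$. The identities
$$
\frac1{u'^2}-\frac1{u^2}+\frac{2(u'-u)}{u^3}=\frac{(u'-u)^2(u+2u')}{u^3u'^2},
\qquad
\frac1{u^3}-\frac1{u'^3}=\frac{(u'-u)(u^2+uu'+u'^2)}{u^3u'^3}
$$
give $|Q(w')-Q(w)-(w'-w)Q'(w)|\lesssim\Delta^CE(z)/r^2$ and
$|Q'(w')-Q'(w)|\lesssim\Delta^CE(z)/r^3$. This proves (b).

For (c) write $W(z)=\int k(z,x)\,d\mu(x)$ with $k(z,x)=t-2qxz/(z-x)^2$. Let
$x_0=z/|z|$ and $d=|x-x_0|\le2$. Then $k(x_0,x)=t+2q/d^2\ge2\kappa/d^2$, and
$k(z,x)=k(x_0,x)+O(y/d^3)$ for $d\ge y$. So $\Re k(z,x)\ge\kappa/d^2$ for
$d\ge Cy$, while $|k(z,x)|\lesssim y^{-2}$ for all $x$. Thus
$P(z)\lesssim y^2|W(z)|+\mu(D(x_0,Cy))$, and (c) follows from (\ref{EL}).
\end{proof}

\subsection{John property}

The key step is the converse of Lemma \ref{l:a}(a). The difficulty is that
the mass near $z$ might be carried by $f$ far away from $w$.

\begin{lemma}\label{l:balance}
We have $P(z)\asymp a(z)$.
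\end{lemma}

\begin{proof}
It is enough to show that $P_{I_0}\lesssim a_{I_0}$ for every arc $I_0$. By
Lemma \ref{l:a}(c),
\begin{equation}\label{start}
P_{I_0}\lesssim a_{I_0}+\sum\mu(I),
\end{equation}
where $I$ runs over a bounded number of arcs of the same generation near $I_0$.
The values of $r$, $P$ and $a$ at these arcs are comparable to those at $I_0$.

Let $t<0$. By (\ref{ball}), (\ref{shadow}) and (\ref{stable}),
$\mu(I)\le L^4a_I+CL^{-2|t|}P_I$. For a large constant $L$ the last term is
absorbed in (\ref{start}).

Let $t>0$. By Lemma \ref{l:holder}, $\langle J\rangle\to0$ along the arcs
$J\subset I$ shrinking to a point $x$. So the maximum along this chain is
attained at a record, and Lemma \ref{l:records}(a) holds for this record with
$f(x)$ in place of $w_J$. By (\ref{shadow}), the points assigned to a record
$J$ of depth $k$ have mass $\lesssim(1+k)^4m_J$. By (D2), the points assigned to
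records of depth at most $k_0$ satisfy $|f(x)-w_I|\lesssim8^{k_0}r_I$. Let
$M_k(I)$ be the largest $m_J$ over the records of depth $k$, or $0$ if there
are none. Using Lemma \ref{l:records}(b) and (\ref{ball}) we get
\begin{equation}\label{escape}
\mu(I)\lesssim\sum_{k\ge0}(1+k)^9M_k(I),\qquad
\mu(I)\lesssim8^{4k_0}a_I+\sum_{k>k_0}(1+k)^9M_k(I).
\end{equation}

Fix a small $\rho>0$. By (D1) only finitely many arcs have $r\ge\rho$, and $\T$
is one of them. Let $\Lambda$ be the maximum of $P/a$ over these arcs, and let
it be attained at $I_0$. We have to bound $\Lambda$ independently of $\rho$, so
assume that it is large. Let $I$ be one of the arcs in (\ref{start}), so that
$a_I\asymp P_I/\Lambda$. We estimate $m_J$ for a record $J$ of depth $k$ in two ways.

First, take $J^+$ and $j\ge k$ from Lemma \ref{l:records}(c) with
$s=\max(r_{I_0},r_J)$. Then $r_{J^+}\ge\rho$, so (\ref{stable}) gives
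$m_{J^+}\lesssim P_{J^+}\le\Lambda a_{J^+}$. By Lemma \ref{l:a}(a),(b),
\begin{equation}\label{first}
m_J\lesssim2^{-jq}m_{J^+}\lesssim2^{-jq}(1+j)^C\Lambda\,a_J
\lesssim2^{-kq/2}\Lambda\,P_I .
\end{equation}

Second, we use that a small value of $a_I$ forces $\mu$ to be spread evenly
over $I$. Let $H(z)=\int\frac{z+x}{z-x}\,d\mu(x)$. Then $\Re H\asymp P/y$ and
$W=t+qzH'$, so $|H'|\lesssim1+a/y^2$ by (\ref{EL}). Let $k>k_0$, and let
$J'\supset J$ have depth $k_0$ in $I$. Join $z_I$ to $z_{J'}$ through the points
of the intermediate arcs. This path has length $\lesssim|I|$, and by
Lemma \ref{l:a}(b) we have $a/y^2\lesssim C_1^{k_0}a_I/|I|^2$ on it, with a
constant $C_1\ge8^4$. Integrating $H'$ and using $|I|^2\lesssim P_I$ we get
$$
P_{J'}\lesssim2^{-k_0}\big(P_I+C_1^{k_0}a_I\big).
$$
Let $k_0$ be the largest integer with $C_1^{k_0}\le\Lambda^{1/2}$. Then
$m_J\lesssim P_J\lesssim P_{J'}\lesssim2^{-k_0}P_I$.

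Substituting both estimates into (\ref{escape}) and (\ref{start}) we obtain
$$
1\lesssim\Lambda^{-1/2}+\sum_{k>k_0}(1+k)^9\min\big(2^{-k_0},\,\Lambda2^{-kq/2}\big).
$$
Since $k_0\asymp\log\Lambda$, the right side tends to $0$ as
$\Lambda\to\infty$. So $\Lambda\lesssim1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:john}]
The set $K$ is a dendrite by Lemma \ref{l:dendrite}. Let $J$ have depth $k$ in
$I$. We claim that
\begin{equation}\label{decay}
\mu(J)\lesssim2^{-\kappa k/2}P_I .
\end{equation}
For $t<0$, by (\ref{shadow}), (D2) and (\ref{stable}) we have
$\mu(J)\lesssim m_J\lesssim2^{-\kappa k}m_I\lesssim2^{-\kappa k}P_I$.

For $t>0$, Lemma \ref{l:balance} shows that (\ref{first}) holds for the records
of every arc, with a constant in place of $\Lambda$. If $J^*$ has depth $j$,
then $r_J\le r_{J^*}$, and so
$m_J\le2^{-(k-j)q}m_{J^*}\lesssim2^{-kq/2}P_I$. This applies to all subarcs of
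$I$, so $M_l(J)\lesssim2^{-(k+l)q/2}P_I$. Now (\ref{decay}) follows from the
first inequality in (\ref{escape}).

Applying (\ref{decay}) to $I$ and its neighbours and using (\ref{chain}), we get
$P_J\lesssim2^{-\kappa k/2}P_I$. Now let $J$ be a record of $I$ of depth $k$, and
take $J^+$ and $j\ge k$ from Lemma \ref{l:records}(c). By
Lemmas \ref{l:balance} and \ref{l:a}(b),
$$
P_{J^+}\asymp a_{J^+}\lesssim(1+j)^Ca_J\asymp(1+j)^CP_J
\lesssim(1+j)^C2^{-\kappa j/2}P_{J^+}.
$$
So $j\lesssim1$, and all records have bounded depth. Hence for every $J$ of depth
$k$ in $I$ we have $(1+k)^2r_J\le\langle J^*\rangle\lesssim r_I$. In particular
$r$ is at least halved in a fixed number of generations, which is
(\ref{john}). Summing (\ref{john}) along a radius gives the last statement.
\end{proof}

\begin{rem}
The range of $t$ cannot be extended to the right. A John domain is a H\"older
domain, so it has $\beta_f(2)<1$ (see \cite{JM}), and then
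$\beta_f(t)<t-1=B(t)$ for all $t\ge2$.
\end{rem}

By (\ref{john}) we have $|f(x)-w_I|\lesssim r_I$ for $x\in I$. So
(\ref{shadow}) becomes
\begin{equation}\label{mass}
\mu(I)\lesssim m_I .
\end{equation}

\begin{theorem}\label{thm:power}
We have $\beta_0=B(t)$. For every extremal pair and all $0<\delta\le1$,
$$
\int_{|z|=1+\delta}|f'|^t\,|dz|\ \asymp\
\max_{g\in\Sigma}\int_{|z|=1+\delta}|g'|^t\,|dz|\ \asymp\ \delta^{-B(t)} .
$$
\end{theorem}

\begin{proof}
Summing (\ref{mass}) over the arcs of length $\asymp\delta$ we get
$\delta^{\beta_0}\int_{|z|=1+\delta}|f'|^t\gtrsim1$. So
$B(t)\ge\beta_f(t)\ge\beta_0$. The upper bound is Corollary \ref{c:upper}.
\end{proof}

\subsection{Every piece is extremal}

From now on we write $B=B(t)$. Thus $t+q=1+B$, which is less than $2$ by
(\ref{upper}).

\begin{lemma}\label{l:good}
If $P_I\le Lm_I$, then $\mu(I)\ge c(L)\,m_I$ with $c(L)>0$. In particular, the
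support of $\mu$ is $\T$.
\end{lemma}

\begin{proof}
Apply (D3) to a subarc of depth $2$ that does not touch the endpoints of $I$,
and let $J$ be the arc of the chain which has depth $k$ in $I$. Then
$$
2^{-k(1+B)}m_I\asymp m_J\lesssim P_J\lesssim\mu(I)+4^{-k}P_I\le\mu(I)+4^{-k}Lm_I .
$$
Since $1+B<2$, the last term is absorbed if $k=k(L)$ is large.
\end{proof}

\begin{theorem}\label{thm:gibbs}
Let $0<t<2$. For every extremal pair, every dyadic arc $I$ and all $0<\delta\le|I|$,
$$
\delta^{B}\int_I|f'((1+\delta)x)|^t\,|dx|\ \asymp\ \mu(I)\ \asymp\ |f'(z_I)|^t|I|^{1+B}.
$$
If $\Delta(z,z')\le L$, then $y(z)\asymp y(z')$ with constants depending on $L$ and $t$.
\end{theorem}

The last statement says that points at comparable distance from $K$ and from
each other have comparable values of Green's function, even if they lie on
different sides of $K$.

We will use Goluzin's inequality \cite[Chapter 4]{Du}: for $z_i\in\D_-$ and
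real $\gamma_i$,
$$
\Big|\sum_{i,j}\gamma_i\gamma_j\log\frac{f(z_i)-f(z_j)}{z_i-z_j}\Big|
\le-\sum_{i,j}\gamma_i\gamma_j\log\Big|1-\frac1{z_i\bar z_j}\Big| .
$$
Put $d(z,z')=|z-z'|+y(z)+y(z')$ and
$d_f(z,z')=|f(z)-f(z')|+r(z)+r(z')$. For $|z|,|z'|\le2$ the modulus of the
difference quotient is comparable to $d_f/d$ by Koebe's theorems, and
$|1-1/(z\bar z')|\asymp d$. So for four points and $\gamma_i=\pm1$,
\begin{equation}\label{goluzin}
\prod_{i,j}d_f(z_i,z_j)^{\gamma_i\gamma_j}\gtrsim\prod_{i,j}d(z_i,z_j)^{2\gamma_i\gamma_j}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:gibbs}]
It is enough to prove that $P_I\lesssim m_I$. Indeed, then $\mu(I)\asymp m_I$ by
Lemma \ref{l:good} and (\ref{mass}), and summing over subarcs gives the
statement about the integral. Also $m\asymp P\asymp a$, so the last statement
follows from Lemma \ref{l:a}(b).

Consider a chain $I_0\supset\dots\supset I_n$ of successive generations. We
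write the subscript $j$ in place of $I_j$ and put
$$
\epsilon_j=m_j/P_j\lesssim1,\qquad T_j=P_j/y_j^2,\qquad u_j=y_j/r_j .
$$
We claim that there is a constant $\eta>0$ such that
\begin{equation}\label{claim}
\epsilon_1+\dots+\epsilon_n\le\eta\quad\Longrightarrow\quad
n\le C\big(1+\log^+(1/\epsilon_0)\big).
\end{equation}
This suffices. Suppose that $\epsilon\ge\vartheta$ at some arc of an infinite
chain. By (\ref{claim}), among the next $N\le C\log(1/\vartheta)$ arcs there is
one with $\epsilon\ge\eta/N$, and $\eta/N\ge\vartheta$ if $\vartheta$ is a small
enough constant. We have $\epsilon\asymp1$ at $\T$, and $\epsilon$ changes by a
bounded factor at each step. So $\epsilon\gtrsim1$ everywhere.

Now we prove (\ref{claim}). By (\ref{chain}) and (\ref{mass}),
$T_0\lesssim T_j\lesssim T_0+\sum_{i=1}^j\epsilon_iT_i$. So for small $\eta$ we have
$T_j\asymp T_0$ for all $j\le n$. By Lemma \ref{l:a}(c) and (\ref{mass}),
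$P_j\lesssim r_j^2|Q(w_j)|+\epsilon_jP_j$, and for $j\ge1$ the last term is absorbed.

By (\ref{john}), $r_j+|w_j-w_i|\lesssim r_i$ for $i\le j$. We split the integral
$Q(w_j)$ according to whether $|f(x)-w_0|$ is larger or smaller than a large
multiple of $r_0$. Expanding the kernel about $w_0$, as in Lemma \ref{l:a}(b), we
see that the far part is $\lesssim a_0/r_0^2\asymp T_0u_0^2$. In the near part
$|f(x)-w_j|\asymp r_i$ for some $1\le i\le j$. Hence
\begin{equation}\label{split}
T_0u_j^2\asymp\frac{P_j}{r_j^2}\lesssim T_0u_0^2+
\sum_{i=1}^j\frac{\mu\{x:|f(x)-w_i|\le Cr_i\}}{r_i^2}.
\end{equation}
By (D1) and (\ref{john}), the $i$-th set is covered by a bounded number of arcs
$J$ with $r_J\asymp r_i$ and $|w_J-w_i|\lesssim r_i$. Let
$U=\max(u_0\epsilon_0^{-1/(2q)},u_1,\dots,u_n)$. We show that these arcs satisfy
\begin{equation}\label{sides}
y_i|J|\lesssim U^2r_i^2 .
\end{equation}

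Let $l\le i$ be the least index with $y_l\le d(z_i,z_J)$. If $l>0$, put
$z^+=z_l$. If $l=0$, let $z^+$ be the point of an arc containing $J$ for which
$r(z^+)\asymp r_0$. In both cases $r(z^+)\asymp r_l$ and
$|f(z^+)-w_l|\lesssim r_l$, and with $y^+=y(z^+)$,
$$
d(z_i,z_l)\lesssim y_l,\quad d(z_J,z^+)\lesssim y^+,\quad
d(z_J,z_l)\lesssim d(z_i,z_J),\quad d(z_i,z^+)\lesssim d(z_l,z^+).
$$
Apply (\ref{goluzin}) with $\gamma=1$ at $z_i,z_J$ and $\gamma=-1$ at $z_l,z^+$.
The left side is comparable to $(r_i/r_l)^4$, and the right side is
$\gtrsim(y_i|J|/(y_ly^+))^2$. So $y_i|J|/r_i^2\lesssim y_ly^+/r_l^2$. If $l>0$, this
is $u_l^2\le U^2$. If $l=0$, then
$m(z^+)\lesssim a(z^+)\asymp a_0\asymp m_0/\epsilon_0$, so
$y^+\lesssim y_0\epsilon_0^{-1/q}$. In both cases (\ref{sides}) follows.

By (\ref{upper}) we have $q\le1$. So (\ref{mass}) and (\ref{sides}) give
$$
\mu(J)\lesssim m_i(|J|/y_i)^q\lesssim m_i(U/u_i)^2=\epsilon_iT_iU^2r_i^2 .
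$$
Substituting into (\ref{split}) we get $u_j^2\lesssim u_0^2+\eta U^2$. For small
$\eta$ this means that $U\lesssim u_0\epsilon_0^{-1/(2q)}$. Finally,
$\epsilon_j=y_j^{B-1}u_j^{-t}/T_j$, and so
$$
1\gtrsim\epsilon_n\asymp\epsilon_0\,2^{n(1-B)}(u_0/u_n)^t
\gtrsim2^{n(1-B)}\epsilon_0^{1+t/(2q)} .
$$
Since $B<1$, this proves (\ref{claim}).
\end{proof}

\section{Strict convexity of the spectrum}\label{sec:convex}

If $B$ had a linear piece, then $\log|f'|$ would have bounded fluctuations
with respect to the extremal measure. We show that $\mu$ is too widely spread
for that.

\begin{theorem}\label{thm:convex}
The universal spectrum $B$ is strictly convex on $[-2,2]$. The universal
dimension spectrum $F$ is continuously differentiable on $(1/2,\infty)$.
\end{theorem}

\begin{proof}
Suppose that $B$ is affine with slope $p$ on an interval
$[t-s,t+s]\subset(-2,2)\setminus\{0\}$. Since $B(0)=0<B(t)$, we have $p\ne0$.
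In this proof constants may depend on $s$. Let $(f,\mu)$ be an extremal pair
for $t$. Put $X_I=\log(|f'(z_I)||I|^p)$, and let $X_n(x)=X_I$ for the arc $I\ni x$
of generation $n$. Then
$$
m_Ie^{\pm sX_I}=|f'(z_I)|^{t\pm s}|I|^{1+B(t\pm s)} .
$$
Apply Lemma \ref{l:local} and Theorem \ref{thm:power} with the exponents $t\pm s$.
The factors $1+|w_J-w_I|/r_I$ are bounded by (\ref{john}). Together with
(\ref{mass}) this gives
\begin{equation}\label{tight}
\int_Ie^{s|X_n-X_I|}\,d\mu\lesssim m_I\qquad\text{for }2^{-n}\le|I| .
\end{equation}

Call $I$ {\em $L$-good} if $m_I\le L\mu(I)$. By (\ref{tight}) there is $u=u(L)$
such that $|X_n-X_I|\le u$ on at least half of the mass of any $L$-good arc $I$.
Consider the maximal $L$-good arcs of generation at most $n$ with $|X_I|>M$. They
are disjoint, and their total mass is at most
$$
2\mu\{|X_n|>M-u\}\lesssim e^{-s(M-u)},
$$
by (\ref{tight}) for $I=\T$. Let $n\to\infty$ and then $M\to\infty$. We conclude
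that for $\mu$-almost every $x$ and every $L$, the values $X_I$ are bounded over
the $L$-good arcs containing $x$.

On the other hand, $\sum_{|I|=2^{-n}}P_I\lesssim1$. By Fatou's lemma, for almost
every $x$ the ratio $P_I/\mu(I)$ has a finite lower limit as $I$ shrinks to $x$.
So for some $L\ge1$ there is a set $Y$ of positive measure whose points lie in
infinitely many arcs with $P_I\le L\mu(I)$. For such an arc,
$m_I\lesssim P_I\le L\mu(I)\lesssim Lm_I$. Let $I_k$ be its chain from (D3). Then
$m_{I_k}\asymp2^{-k(1+B)}m_I$, and by (\ref{chain}) and (\ref{mass}),
$$
P_{I_k}\lesssim4^{-k}P_I+\sum_{j=1}^k4^{j-k}m_{I_j}\lesssim Lm_{I_k}.
$$
By Lemma \ref{l:good}, $I$ and all the $I_k$ are $L'$-good, where $L'$ depends only
on $L$. Moreover,
$$
\mu(I_k)\ge c(L,k)\,\mu(I),\qquad|X_{I_k}-X_I|=|p|\,k\log2+O(1).
$$
By L\'evy's conditional Borel--Cantelli lemma, applied along each residue class of
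generations modulo $k$, almost every $x\in Y$ lies in $I_k$ for one of these arcs
$I$. This holds for every $k$. So $X$ is unbounded over the $L'$-good arcs
containing $x$, which is a contradiction.

Since $B(t)=|t|-1$ for $|t|\ge2$, the infimum in (\ref{legendre}) is attained in
$[-2,2]$ when $\alpha>1/2$. By strict convexity it is attained at a single point.
So the concave function $F$ is differentiable, and hence $C^1$.
\end{proof}

\section{Appendix: the coefficient problem}\label{sec:coef}

Here $t=1$, so that $q=B(1)=\gamma$. Let $B_n$ be the maximum of $|b_n|$ on
$\Sigma$, and let $A_n$ be the supremum of $|a_n|$ over univalent functions
$\phi(z)=\sum a_nz^n$ from the unit disc $\D$ into itself.

\begin{theorem}\label{thm:coef}
We have $A_n\asymp B_n\asymp n^{\gamma-1}$ for all $n\ge1$.
\end{theorem}

\begin{proof}
By Cauchy's formula, $n|b_n|\lesssim\int_{|z|=1+1/n}|f'|\lesssim n^\gamma$. For a
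bounded function $\phi$ consider $\phi(1/z)$. The proofs of Lemma \ref{l:local}
and Lemma \ref{l:records}(a),(b) use only univalence, and $r\lesssim1$ still
holds. Group the arcs of generation $l$ according to their records in $\T$, and
use Lemma \ref{l:local} with Corollary \ref{c:upper} in each record. We get
$$
\sum_{|J|=2^{-l}}m_J\lesssim\sum_{k\ge0}(1+k)^72^{-kq}\lesssim1 .
$$
So $\int_{|z|=1-\delta}|\phi'|\lesssim\delta^{-\gamma}$, and $A_n\lesssim n^{\gamma-1}$.

For the lower bounds we may assume that $n$ is large. We use the modification
method of Carleson and Jones \cite{CJ}. Let $(f,\mu)$ be an extremal pair for
$t=1$, let $R=1+M/n$ with a large constant $M$, and put $f_1(z)=f(Rz)/R$. By
Theorem \ref{thm:power}, $\int_\T|f_1'|\asymp(n/M)^\gamma$.

On $\T$ the function $\overline{f_1'}/|f_1'|$ is Lipschitz with constant
$O(n/M)$. So if $M$ is large, its Fej\'er mean $p$ of degree $n-2$ satisfies
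$|p|\le1$ and $\Re(pf_1')\ge|f_1'|/2$ on $\T$. Fix such an $M$ and put
$$
v(z)=\eta\,n^{-1}z^{-n}p(z),\qquad f_2=f_1+vf_1',
$$
where $\eta$ is a small constant. We have $v=O(z^{-2})$ at infinity and
$|v|\lesssim\eta/n$ for $|z|\ge1-1/n$. By Koebe's theorem,
$f_2(z)=f_1(z+\tilde v(z))$ in this region, with $\tilde v$ holomorphic and
$|\tilde v|\lesssim\eta/n$. Then $|\tilde v'|\lesssim\eta$ in $\D_-$, so
$z+\tilde v(z)$ is injective there, and $f_2\in\Sigma$. The coefficients of
$z^{-n}$ in $f_2$ and $f_1$ differ by
$$
\frac{\eta}{2\pi n}\int_\T pf_1'\,|dz| ,
$$
which has modulus $\gtrsim n^{\gamma-1}$. Hence $B_n\gtrsim n^{\gamma-1}$.

Finally, let $\sigma$ map $\D$ conformally onto $\D_-\cap D(1,1)$, and put
$\phi=(f\circ\sigma)/5$. This function maps $\D$ into $\D$. The map $\sigma$ extends
conformally across an arc of $\T$, so Theorem \ref{thm:gibbs} gives
$\int_{|z|=1-\delta}|\phi'|\gtrsim\delta^{-\gamma}$. We repeat the argument with
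$\phi_1(z)=\phi(z/R)$ and $v=\eta\,n^{-1}z^np(z)$. The modified function
$\phi_1(z+\tilde v(z))$ is univalent and takes its values in $\phi(\D)$. Hence
$A_n\gtrsim n^{\gamma-1}$.
\end{proof}

\end{document}
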